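# Random dynamical systems for parabolic Itô equations with nonlinear multiplicative noise: a sharp trace criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A\ge0$ be self-adjoint. We prove that $du=(-Au+F(u))dt+G(u)dW$ generates a random dynamical system for all $F$ and all Hilbert–Schmidt-valued $G$ with bounded Lipschitz derivatives if and only if $\operatorname{tr}(1+A)^{-1}<\infty$. For reaction–diffusion systems, whose coefficients act pointwise, we obtain a random dynamical system in every dimension, including the case of space-time white noise in dimension one.

## 1. Introduction

The solution of an Itô equation is defined outside a null set that depends on the initial datum. In finite dimensions, Kolmogorov's continuity theorem removes this dependence and leads to a random dynamical system [1, 14]. That argument fails in infinite dimensions. Whether parabolic equations with general nonlinear multiplicative Wiener noise generate random dynamical systems is a long-standing open problem; see [6, 9, 12].

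### Previous results

* **Linear noise.** Flows were constructed by Flandoli [7], by Mohammed, Zhang and Zhao [16] (for instance when $A^{-\alpha}$ is trace class for some $\alpha<1$), and by Goldys and Peszat [10]. Skorokhod's example shows that a flow need not exist; see [10].
* **Nonlinear noise via rough paths.** Garrido-Atienza, Lu and Schmalfuß [8] and Hesse and Neamţu [12, 13] obtain random dynamical systems for three times differentiable $G$. They need further structure, such as extra mapping properties of $G$ or finite-dimensional noise.
* **Heat equations via regularity structures.** Hairer and Pardoux [11] gave a local pathwise theory for space-time white noise. Esquivel and Weber [6] constructed a flow on $L^\infty(\mathbb T)$ for the scalar Allen–Cahn equation with diffusion coefficient in $C_b^5$, and a differentiable flow for $C_b^6$. Esquivel and Schwarzfischer [5] proved a priori bounds for the generalized parabolic Anderson model in the full subcritical regime. Ghani Varzaneh [9] constructed random dynamical systems and invariant manifolds for noises of regularity above $-4/3$, given such bounds. In this approach the number of derivatives required grows with the roughness of the noise.

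### New results

Write $\mathcal L^k$ for the class of $k$ times Fréchet differentiable maps whose derivatives of orders $0,\dots,k$ are globally Lipschitz. Thus a map in $\mathcal L^1$ has a bounded Lipschitz derivative but may itself be unbounded. Write $\mathcal L^k_{\rm loc}$ when the Lipschitz bounds are required only on bounded sets.

The noise is realised on its canonical two-sided space $\Omega$, with shifts $\theta_t$ and increment filtration $(\mathcal F_t)$. An equation on a Banach space $E$ *generates a random dynamical system* (RDS) if there are a shift-invariant set $\Omega_0$ of full measure, with the trace $\sigma$-algebra, and a measurable map $\varphi:[0,\infty)\times\Omega_0\times E\to E$ such that:

* $\varphi(\cdot,\cdot,x)$ is the mild Itô solution starting from $x$;
* $\varphi(0,\omega)=\mathrm{id}$ and $\varphi(t+s,\omega)=\varphi(t,\theta_s\omega)\circ\varphi(s,\omega)$ for all $s,t\ge0$ and all $\omega\in\Omega_0$;
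* $(s,t,x)\mapsto\varphi(t,\theta_s\omega,x)$ is continuous for all $\omega\in\Omega_0$.

The RDS is *compact* if each $\varphi(t,\omega)$, $t>0$, maps bounded sets to relatively compact sets. It is *of class* $\mathcal L^k_{\rm loc}$ if each $\varphi(t,\omega)$ is.

Let $H,U$ be separable infinite-dimensional Hilbert spaces, $W$ a cylindrical Wiener process on $U$, and $A\ge0$ a self-adjoint operator on $H$. Consider
$$du=(-Au+F(u))\,dt+G(u)\,dW,\qquad F:H\to H,\quad G:H\to L_2(U,H).\tag{1.1}$$

**Theorem 1.** *The following are equivalent.*

1. $\operatorname{tr}(1+A)^{-1}<\infty$.
2. *Equation (1.1) generates an RDS on $H$ for all $F,G\in\mathcal L^1$.*

*If these hold and $F,G\in\mathcal L^{k+1}$ with $k\ge0$, the RDS is compact and of class $\mathcal L^k_{\rm loc}$.*

No smoothing, commutativity or finite-rank condition is imposed on $G$. For a power $A=(-\Delta)^s$ of the Dirichlet Laplacian on a bounded domain in $\mathbb R^d$, the criterion reads $2s>d$.

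For pointwise coefficients there is no restriction on the dimension. Consider
$$du=(\Delta u+f(u))\,dt+g(u)\,dW\quad\text{on }\mathbb T^d,\qquad f:\mathbb R^m\to\mathbb R^m,\quad g:\mathbb R^m\to\mathbb R^{m\times m'}.\tag{1.2}$$
The $m'$ components of the Gaussian noise are independent, white in time and spatially homogeneous. Their spatial covariance is a finite, nonnegative, positive-definite measure $\Gamma$. With $\mathsf p_t$ the heat kernel, we assume
$$\int\mathsf p_t\,d\Gamma\le Ct^{-\zeta}\quad(0<t\le4)\qquad\text{for some }\zeta\in[0,1).\tag{1.3}$$
This covers space-time white noise for $d=1$ and covariance densities bounded by $C|z|^{-a}$ with $a<\min(2,d)$.

**Theorem 2.** *Assume (1.3), $k\ge0$ and $g\in\mathcal L^{k+1}$. Assume also that either*

* *(a) $f\in\mathcal L^{k+1}$, or*
* *(b) $f\in\mathcal L^{k+1}_{\rm loc}$, $|Df(a)|\le C_f(1+|a|)^\nu$ and $a\cdot f(a)\le C_f-c_f|a|^{2+\nu}$ for some $\nu,c_f,C_f>0$.*

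*Then (1.2) generates a compact RDS of class $\mathcal L^k_{\rm loc}$ on $C(\mathbb T^d;\mathbb R^m)$.*

For the Allen–Cahn equation with continuous data, this replaces the hypotheses $C_b^5$ and $C_b^6$ of [6] by $\mathcal L^1$ and $\mathcal L^2$. It also allows systems, unbounded $g$ and equations without damping. The smoothness required does not depend on $\zeta$. Unlike the pathwise theories, our method needs noise that is white in time. We do not settle the case of merely Lipschitz coefficients.

### Method

Our argument has features in common with the one used by Lin, Neamţu and Zeng [15] to construct stable manifolds for fractional noise. Since initial data cannot be assumed regular, they measure size in the state space $\mathcal B$ and increments in a weaker space $\mathcal B_{-\beta}$ of the scale generated by the linear part. They then write the solution as a discrete variation-of-constants sum over time intervals. Their integral requires $\beta>1/2$.

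We also use two norms, the weaker corresponding to $\beta=1/2$, for increments in the initial datum. The Itô isometry supplies the weak norm, and the trace condition says exactly that the unit ball of $H$ has finite Gaussian width in it.

The new ingredient is an induction on the time scale. For $n$ solutions, a union bound works on very short intervals whose length depends on $n$. We propagate the bound, without loss, to intervals whose length does not depend on $n$.

We borrow chaining on ellipsoids [18], coverings of images of balls from attractor theory [4], difference quotients as extra variables [14], and perfection through almost every time shift [1].

## 2. The ball property

Call an equation *admissible* if its coefficients are globally Lipschitz and it is one of the following:

* equation (1.1) with $\operatorname{tr}(1+A)^{-1}<\infty$, on $E=H$;
* equation (1.2) with (1.3), on $E=C(\mathbb T^d;\mathbb R^m)$.

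In both cases the linear semigroup $S(t)$ is strongly continuous, contractive, and compact for $t>0$. We write $|\cdot|$ for the norm of $E$ and $\|\cdot\|_q$ for that of $L^q(\Omega)$.

We use the standard Itô theory [2, 3]. Every $\mathcal F_s$-measurable datum gives a mild solution with continuous paths in $E$, and uniqueness holds up to stopping times. The solution depends continuously in probability on the datum. Conditionally on $\mathcal F_s$, the datum may be treated as deterministic. For deterministic data, the supremum of the norm over a compact interval has all moments.

Let $\mathbb D$ be the set of dyadic rationals. A *dyadic interval* has the form $[j\tau,(j+1)\tau]$ with $j\in\mathbb Z$. The lengths $\tau,\sigma$ are always negative integer powers of $2$. A *trajectory* is a solution started at some $s\in\mathbb D$ from an $\mathcal F_s$-measurable datum. For two trajectories put
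$$D_{[a,b]}(u,v)=\sup_{a\le t\le b}|u_t-v_t-S(t-a)(u_a-v_a)|.$$
This is a pseudometric in $(u,v)$, and $D_{[r,t]}\le D_{[r,s]}+D_{[s,t]}$.

**Definition.** Property $\mathbf B(\tau,\varepsilon,p)$ means the following. Take any dyadic interval $I=[a,b]$ of length $\tau$, any $\rho>0$, any trajectory $v$ defined on $I$, and any countable family $\mathcal U$ of trajectories. Then, outside an event of probability at most $p$,
$$|u_s-v_s|\le\rho\quad\Longrightarrow\quad D_{[s,b]}(u,v)\le\varepsilon\rho\tag{2.1}$$
for all $u\in\mathcal U$ and all $s\in\mathbb D\cap I$ at which $u$ is defined.

The equation has the *ball property* if, for each $\varepsilon>0$, $\mathbf B(\tau,\varepsilon,\tau^2)$ holds for all small $\tau$.

By monotone convergence, it suffices to check (2.1) for finite families, with constants independent of their size.

## 3. The ball property under the trace condition

**Proposition 3.** *Let (1.1) be admissible and $0<\varepsilon\le1/16$. There are $c,\tau_0>0$ such that $\mathbf B(\tau,\varepsilon,e^{-c/\tau})$ holds for $\tau\le\tau_0$.*

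*Proof.* Let $L\ge1$ bound the Lipschitz constants of $F$ and $G$. Constants $C$ depend only on $L$.

**Step 1: two trajectories.** Define the weak norm
$$[y]_\sigma=\Big(\int_0^\sigma|S(t)y|^2dt\Big)^{1/2}\le\sqrt\sigma\,|y|.$$
For contraction semigroups on Hilbert space, there is a universal $C_*\ge1$ such that, for progressively measurable $\Psi$ and $q\ge2$,
$$\Big\|\sup_{t\le\sigma}\Big|\int_0^tS(t-r)\Psi_r\,dW_r\Big|\Big\|_q\le C_*\sqrt q\,\Big\|\Big(\int_0^\sigma\|\Psi_r\|_{L_2}^2dr\Big)^{1/2}\Big\|_q.$$
This follows from unitary dilation and the Burkholder–Davis–Gundy inequality with constant $O(\sqrt q)$; see [17].

Let $K=[a,a+\sigma]$, and suppose $u_a,v_a$ are deterministic with difference $y$. Since $\|u-v\|_{L^2(K;H)}\le[y]_\sigma+\sqrt\sigma D_K$, the mild formula gives
$$\|D_K\|_q\le2C_*L\sqrt q\,\big([y]_\sigma+\sqrt\sigma\|D_K\|_q\big).$$
Put $C_0=4eC_*L$. Absorbing the last term, using Markov's inequality and conditioning, we obtain for arbitrary trajectories
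$$\mathbb P\big(D_K(u,v)>C_0\sqrt q\,[u_a-v_a]_\sigma\big)\le e^{-q}\qquad(q\ge2,\ C_0^2q\sigma\le1).\tag{3.1}$$

**Step 2: nets.** Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $A$. For $i\ge0$, let $P_i$ project onto the eigenvectors with indices in $[2^i,2^{i+1})$. With $1/0=\infty$, put
$$\mu_i=\lambda_{2^i},\qquad m_i(\sigma)=2^{i/2}(\sigma\wedge\mu_i^{-1})^{1/2},\qquad\kappa(\sigma)^2=\sum_im_i(\sigma)^2.$$
By the trace condition, Cauchy condensation and dominated convergence, $\kappa(\sigma)\to0$ as $\sigma\to0$. Also
$$[y]_\sigma\le\sum_i(\sigma\wedge\mu_i^{-1})^{1/2}|P_iy|.$$

For $|y|\le1$, let $\alpha_i$ be the least of $1,\frac12,\frac14,\dots,4^{-i}$ that is at least $|P_iy|$. Then $\alpha_i\le2|P_iy|+4^{-i}$.

For $i<j$, fix a $2^{i-j}$-net of the unit ball of $P_iH$ with at most $(3\cdot2^{j-i})^{2^i}$ points. Define $\pi_jy$ blockwise. For $i<j$, its $i$-th block is $\alpha_i$ times a net point nearest to $P_iy/\alpha_i$. Its other blocks vanish. The range $Z_j$ of $\pi_j$ satisfies
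$$\log|Z_j|\le\sum_{i<j}\big(\log(2i+1)+2^i\log(3\cdot2^{j-i})\big)\le4\cdot2^j.$$
With $\Lambda_j=\sum_i(1\wedge2^{i-j})P_i$, we have
$$|P_i(y-\pi_jy)|\le\alpha_i(1\wedge2^{i-j}),\qquad|y-\pi_jy|\le2|\Lambda_jy|+2^{1-j}\le4.\tag{3.2}$$

**Step 3: the induction.** Let $c\le1/32$ be a power of $2$ with $C_0\sqrt{2c}\le\varepsilon$, and let $\tau_0\le c^2$. Both will be decreased in Step 5.

Fix $n$. Let $\mathbf B_n(\tau)$ be the assertion of the proposition for families of at most $n$ trajectories. Let $\mathbf B_n^0(\tau)$ be its special case in which $s$ is the left endpoint.

By (3.1) with $q=2c/\tau$, the failure probability in $\mathbf B^0_n(\tau)$ is at most $ne^{-2c/\tau}$. So $\mathbf B_n^0(\tau)$ holds for all $\tau$ below a threshold depending on $n$. It therefore suffices to prove, with $c$ and $\tau_0$ independent of $n$, that
$$\mathbf B_n^0(\sigma)\text{ for all }\sigma<\tau\quad\Longrightarrow\quad\mathbf B_n(\tau)\qquad(\tau\le\tau_0).$$

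Fix $I,v,\mathcal U,\rho$. Multiplying the norm of $H$ by a constant changes neither $L$ nor the eigenvalues, so we may assume $\rho=1/2$. Put $N=c/(32\tau)\ge1$.

For a dyadic interval $K\subset I$ of length $\sigma=2^{-h}\tau$, $h\ge1$, define integers $J_0<J$ by
$$2^{J_0}=2^{\lfloor h/2\rfloor}N,\qquad2^J=2^hN=c/(32\sigma).$$
Let $a_K$ be the left endpoint of $K$, and let $v^z$ be the trajectory started at $a_K$ from $v_{a_K}+z$. Consider two conditions.

* **(E1)** For $J_0\le j\le J$, $z\in Z_j$ and $z'\in Z_{j-1}$ (with $z'=0$ instead when $j=J_0$),
$$D_K(v^z,v^{z'})\le8C_02^{j/2}[z-z']_\sigma.$$
* **(E2)** For $z\in Z_J$, $\rho'\in\{4,2,1,\dots,2^{-J}\}$ and $u\in\mathcal U$ defined on $K$,
$$|u_{a_K}-v^z_{a_K}|\le\rho'\quad\Longrightarrow\quad D_K(u,v^z)\le\varepsilon\rho'.$$

Apply (3.1) with $q=64\cdot2^j$, which is allowed because $q\sigma\le2c$. There are at most $e^{6\cdot2^j}$ pairs at level $j$. So (E1) fails with probability at most $2e^{-58\cdot2^{J_0}}$.

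By $\mathbf B_n^0(\sigma)$, condition (E2) fails with probability at most $(J+3)e^{4\cdot2^J}e^{-32\cdot2^J}\le e^{-26\cdot2^J}$.

Hence both conditions hold for every $K$ outside an event of probability at most
$$\sum_{h\ge1}2^h\big(2e^{-58N2^{\lfloor h/2\rfloor}}+e^{-26N2^h}\big)\le e^{-32N}=e^{-c/\tau}.$$
The rest of the proof is deterministic, on the complement of this event.

**Step 4: one subinterval.** Let $u\in\mathcal U$ be defined on $K$, and suppose $y=u_{a_K}-v_{a_K}$ satisfies $|y|\le1$. Connect $u$ to $v$ through $v^{\pi_Jy},\dots,v^{\pi_{J_0}y}$.

Using (E2) with the least possible $\rho'$, together with (3.2) and $\varepsilon\le1/16$, gives
$$D_K(u,v^{\pi_Jy})\le\tfrac14|\Lambda_Jy|+2^{-J}\le\tfrac14|\Lambda_Jy|+32c\,2^{-h}.$$
Since $|\pi_{J_0}y|\le5$, (E1) gives $D_K(v^{\pi_{J_0}y},v)\le C\sqrt c\,2^{-h/4}$.

The $i$-th block of $\pi_jy-\pi_{j-1}y$ has norm at most $3\alpha_i2^{i-j}$ for $i<j$, and vanishes otherwise. So the remaining links contribute at most
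$$24C_0\sum_i\alpha_i(\sigma\wedge\mu_i^{-1})^{1/2}\sum_{j>i}2^{i-j/2}\le C\sum_im_i(\sigma)|P_iy|+C\sqrt\sigma.$$
Altogether,
$$D_K(u,v)\le C\sqrt c\,(\sigma/\tau)^{1/4}+Q_\sigma(y),\qquad Q_\sigma(y):=\tfrac14|\Lambda_Jy|+C\sum_im_i(\sigma)|P_iy|.\tag{3.3}$$

The seminorms $Q_\sigma$ satisfy, for every $y\in H$,
$$Q_\sigma(y)\le\big(\tfrac14+C\kappa(\tau)\big)|y|,\qquad\sum_{\sigma<\tau}\sup_{t\ge\sigma/2}Q_\sigma(S(t)y)\le Cc^{-1/2}\kappa(\tau)|y|.\tag{3.4}$$
The first bound is Cauchy–Schwarz. For the second, use $1\wedge2^{i-J}\le2^{(i-J)/2}$ to obtain
$$\sup_{t\ge\sigma/2}Q_\sigma(S(t)y)\le Cc^{-1/2}\sum_i2^{i/2}\sqrt\sigma\,e^{-\mu_i\sigma/2}|P_iy|.$$
The sum of $\sqrt\sigma e^{-\mu\sigma/2}$ over dyadic $\sigma<\tau$ is at most $C(\tau\wedge\mu^{-1})^{1/2}$. Cauchy–Schwarz then gives the second bound.

**Step 5: the discrete variation-of-constants sum.** Let $b$ be the right endpoint of $I$. Suppose $|u_s-v_s|\le1/2$ for some $s\in\mathbb D\cap I$ with $s<b$. We split $[s,b]$ into dyadic intervals $K_l=[t_{l-1},t_l]$ of lengths $\sigma_l$, and write $d_l=D_{K_l}(u,v)$.

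By path continuity, we can choose $K_1$ starting at $t_0=s$ so short that $\sigma_1<\tau$ and $d_1\le\varepsilon/8$. While $t_l<b$, set $\sigma_{l+1}=2\sigma_l$ if $t_l\in2\sigma_l\mathbb Z$, and $\sigma_{l+1}=\sigma_l$ otherwise. Each length occurs at most twice, and each $K_l$ is a proper dyadic subinterval of $I$. So the process ends at $b$.

Put $y_l=u_{t_l}-v_{t_l}$, $r_0=y_0$ and $r_l=y_l-S(\sigma_l)y_{l-1}$. Then $|r_l|\le d_l$ for $l\ge1$, and
$$y_l=r_l+\sum_{i<l}S(t_l-t_i)r_i,\qquad t_l-t_i\ge\sigma_l\ge\sigma_{l+1}/2\quad(i<l).$$

Let $\Sigma_\ell=d_1+\dots+d_\ell$, and suppose $\Sigma_\ell\le\varepsilon/2$. Then $\sum_{i\le\ell}|r_i|\le1$, so (3.3) applies on $K_2,\dots,K_{\ell+1}$. Insert the formula for $y_l$ into $Q_{\sigma_{l+1}}(y_l)$ and sum over $l$. Use the first bound in (3.4) for the terms $r_l$, and the second for the terms $S(t_l-t_i)r_i$. This gives
$$\Sigma_{\ell+1}\le d_1+\tfrac14\Sigma_\ell+C\sqrt c+Cc^{-1/2}\kappa(\tau).$$
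Choose $c$ with $C\sqrt c\le\varepsilon/8$, and then $\tau_0$ with $Cc^{-1/2}\kappa(\tau_0)\le\varepsilon/8$. These choices do not depend on $n$, and they give $\Sigma_{\ell+1}\le\varepsilon/2$.

By induction on $\ell$ and subadditivity, $D_{[s,b]}(u,v)\le\varepsilon/2=\varepsilon\rho$. ∎

## 4. The ball property for pointwise coefficients

Here locality replaces the trace condition. On the spatial scale $\sqrt\sigma$, the image of a ball under $S(\sigma)$ has covering numbers that do not depend on $\sigma$.

**Proposition 4.** *There are $\gamma\in(0,1)$ and $\eta_0,\tau_0,C_3>0$, depending only on $d,m,m'$ and the constants in (1.3), with the following property. Let $f,g$ have Lipschitz constants $L_f,L_g$, and put $\eta(\tau)=L_f\tau+L_g\tau^\gamma$. If $\tau\le\tau_0$ and $\eta(\tau)\le\eta_0$, then (1.2) satisfies $\mathbf B(\tau,C_3\eta(\tau),\tau^2)$.*

*Proof.* Put $\alpha=(1-\zeta)/4$, $\gamma=\alpha/4$ and $q_\sigma=\sigma^{-2\gamma}$. All lengths below are at most $\tau$. Note that $\eta(\sigma)\le2^{-\gamma}\eta(2\sigma)$.

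**Step 1: weights.** Let $\mathcal W_\sigma$ be the set of $w:\mathbb T^d\to(0,\infty)$ for which $\log w$ is $\beta\sigma^{-1/2}$-Lipschitz. Write $|y|_w=\sup_zw(z)|y(z)|$, and let $D^w$ denote $D$ computed in this norm.

By the Gaussian formula for $\mathsf p_t$, we can fix $\beta\in(0,1]$ so small that, for $t\le\sigma$ and $w\in\mathcal W_\sigma$,
$$|S(t)y|_w\le2^{\gamma/4}|y|_w,\qquad w(z)\big(\mathsf p_t+\sqrt t\,|\nabla\mathsf p_t|\big)(z-z')\le C\,\mathsf p_{2t}(z-z')\,w(z').\tag{4.1}$$

**Step 2: two trajectories.** We use the factorization formula [3]:
$$X_t:=\int_0^tS(t-r)(\Psi_r\,dW_r)=\frac{\sin\pi\alpha}{\pi}\int_0^t(t-s)^{\alpha-1}S(t-s)Y_s\,ds,$$
where $Y_s=\int_0^s(s-r)^{-\alpha}S(s-r)(\Psi_r\,dW_r)$.

Let $\Psi^*=\sup_{r\le\sigma}|\Psi_r|_w$. By (4.1) and (1.3), the stochastic integral $w(z)Y_s(z)$ has quadratic variation at most
$$C(\Psi^*)^2\int_0^sr^{-2\alpha-\zeta}dr\le C(\Psi^*)^2.$$
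Hence $\|w(z)Y_s(z)\|_q\le C\sqrt q\,\|\Psi^*\|_q$.

Also, (4.1) gives $|S(t)Y|_w\le Ct^{-d/(2q)}\|wY\|_{L^q(\mathbb T^d)}$. For $q\ge(d+2)/\alpha$, Hölder's inequality in time therefore yields
$$\Big\|\sup_{t\le\sigma}|X_t|_w\Big\|_q\le C\sqrt q\,\sigma^{\alpha/2}\|\Psi^*\|_q,$$
with $C$ independent of $q$.

Take $q=q_\sigma$, so that $\sqrt q\,\sigma^{\alpha/2}=\sigma^\gamma$. Since $f$ and $g$ act pointwise, they have the same Lipschitz constants in every weighted norm. For small $\tau_0$ and $\eta_0$, the mild formula and absorption give, for deterministic data,
$$\|D^w_{[0,\sigma]}(u,v)\|_{q_\sigma}\le C_1\eta(\sigma)\,|u_0-v_0|_w.\tag{4.2}$$

**Step 3: doubling the interval.** Fix $n$. Let $M(\sigma)$ be the least constant such that
$$\Big\|\max_{i\le n}D^w_{[0,\sigma]}(u^i,v)\Big\|_{q_\sigma}\le M(\sigma)\max_{i\le n}|u_0^i-v_0|_w$$
for all $w\in\mathcal W_\sigma$ and all deterministic data. The same bound holds on $[a,a+\sigma]$ conditionally on $\mathcal F_a$, for $\mathcal F_a$-measurable data and sets of indices. By (4.2),
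$$M(\sigma)\le n^{1/q_\sigma}C_1\eta(\sigma).\tag{4.3}$$

Define $\vartheta>0$ by $2^{\gamma/4}+8\vartheta=2^{\gamma/2}$. Let $w\in\mathcal W_{2\sigma}\subset\mathcal W_\sigma$, and suppose $y_i=u^i_0-v_0$ satisfies $|y_i|_w\le1$ for all $i$. Put $V=\max_iD^w_{[0,\sigma]}(u^i,v)$, so that $\|V\|_{q_\sigma}\le M(\sigma)$.

Choose a $\sqrt\sigma$-dense set of at most $C\sigma^{-d/2}$ points $z\in\mathbb T^d$, and define
$$w_z=w\exp\big(-\beta\operatorname{dist}(\cdot,z)/(4\sqrt\sigma)\big).$$
Then $w_z\in\mathcal W_\sigma$, because $2^{-1/2}+\frac14<1$. Moreover $|y|_{w_z}\le|y|_w\le2\max_z|y|_{w_z}$.

By (4.1), the functions $wS(\sigma)y_i$ are bounded by $C$ and are $C\sigma^{-1/2}$-Lipschitz. To determine $S(\sigma)y_i$ within $\vartheta$ in $|\cdot|_{w_z}$, it thus suffices to know $wS(\sigma)y_i$ to a fixed accuracy on a grid of mesh comparable to $\sqrt\sigma$, inside a ball about $z$ of radius comparable to $\sqrt\sigma$. Such a grid has boundedly many points. So for each $z$ the indices split into at most $N_0$ classes, within each of which
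$$|S(\sigma)(y_i-y_j)|_{w_z}\le\vartheta.$$
The number $N_0$ does not depend on $n,\sigma,w$ or $z$.

For a class $\mathcal C$, pick $j\in\mathcal C$ and start a trajectory $v'$ at time $\sigma$ from $v_\sigma+S(\sigma)y_j$. For $i\in\mathcal C$ we have $|u^i_\sigma-v'_\sigma|_{w_z}\le\vartheta+V$. Condition on $\mathcal F_\sigma$. Compare the $u^i$ with $v'$ using the definition of $M$, and compare $v'$ with $v$ using (4.2). This gives
$$\Big\|\max_{i\in\mathcal C}D^{w_z}_{[\sigma,2\sigma]}(u^i,v)\Big\|_{q_\sigma}\le M(\sigma)\big(\vartheta+M(\sigma)\big)+2C_1\eta(\sigma).$$

For small $\tau_0$, the number of pairs $(z,\mathcal C)$ is at most $CN_0\sigma^{-d/2}\le2^{q_\sigma}$. So maximising over them costs a factor $2$ in $L^{q_\sigma}$. Since $D^w_{[0,2\sigma]}\le2^{\gamma/4}D^w_{[0,\sigma]}+D^w_{[\sigma,2\sigma]}$ and $q_{2\sigma}\le q_\sigma$, we conclude that
$$M(2\sigma)\le\big(2^{\gamma/4}+4\vartheta+4M(\sigma)\big)M(\sigma)+8C_1\eta(\sigma).\tag{4.4}$$

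Put $C_2=8C_1/(2^\gamma-2^{\gamma/2})$, and require $C_2\eta_0\le\vartheta$. By (4.3), $M(\sigma)\le C_2\eta(\sigma)$ for all sufficiently small $\sigma$. By (4.4), this inequality passes from $\sigma$ to $2\sigma$. It therefore holds for all $\sigma\le\tau$, whatever $n$ is.

**Step 4: all starting times.** Take $w=1$, and let $K\subseteq I$ be a dyadic interval of length $\sigma$. By Markov's inequality, outside an event of probability $e^{-q_\sigma}$, every $u\in\mathcal U$ within $2\rho$ of $v$ at the left endpoint of $K$ satisfies
$$D_K(u,v)\le2eC_2\eta(\sigma)\rho.$$
For small $\tau_0$, these probabilities sum over all $K$ to at most $\tau^2$.

Put $C_3=2eC_2/(1-2^{-\gamma})$, and require $C_3\eta_0\le1$. For $s\in\mathbb D\cap I$, the interval $[s,b]$ is a union of consecutive dyadic intervals of distinct lengths. The bounds for these intervals sum to at most $C_3\eta(\tau)\rho\le\rho$. So if $|u_s-v_s|\le\rho$, then inductively $u$ stays within $2\rho$ of $v$, and $D_{[s,b]}(u,v)\le C_3\eta(\tau)\rho$. ∎

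## 5. From the ball property to a random dynamical system

Every admissible equation has the ball property, by Propositions 3 and 4. The next result therefore proves Theorem 2(a) and all of Theorem 1 except necessity.

**Proposition 5.** *An admissible equation with coefficients in $\mathcal L^{k+1}$ generates a compact RDS of class $\mathcal L^k_{\rm loc}$.*

*Proof.* Let $E_0\subset E$ be a countable dense $\mathbb Q$-linear subspace. For $x\in E_0$, fix a Borel version $\Phi_x:\Omega\to C([0,\infty);E)$ of the solution from $x$. Then $u_{s,t}(x)=\Phi_x(\theta_s\omega)(t-s)$ is the solution started at time $s$.

For positive integers $T,R$, let $\mathcal U_{T,R}$ consist of these trajectories with $s\in\mathbb D\cap[-T,T]$ and $|x|\le R$, considered up to time $T$. Put $v=u_{-T,\cdot}(0)$.

Divide $[-T,T]$ into $n=2T/\tau$ dyadic intervals, called *cells*. If we apply the ball property once on each cell, all the conclusions hold with probability at least $1-2T\tau$.

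**Step 1: boundedness.** Choose $\rho_0$ so that $R+\sup|v|\le\rho_0$ with probability close to one. Apply the ball property with $\varepsilon=1$ and radius $2^{l-1}\rho_0$ on the $l$-th cell. With probability close to one, all members of $\mathcal U_{T,R}$ then stay within $2^n\rho_0$ of $v$.

Hence $\mathcal U_{T,R}$ is almost surely uniformly bounded. Let $\Omega_\rho$ be the event that it is bounded by $\rho$, so that $\mathbb P(\Omega_\rho)\to1$ as $\rho\to\infty$.

Now apply the ball property with radius $2\rho$ and arbitrary $\varepsilon$. On $\Omega_\rho$, outside an event of probability $2T\tau$, we get
$$|u_{s,t}(x)-S(t-s)x|\le|v_t-S(t-s)v_s|+4\varepsilon\rho\qquad(t-s\le\tau).$$
The first term on the right tends to zero uniformly as $\tau\to0$, because $v$ is continuous. Thus
$$\lim_{\tau\to0}\ \sup_{\mathcal U_{T,R},\ t-s\le\tau}|u_{s,t}(x)-S(t-s)x|=0\tag{5.1}$$
in probability. By monotonicity in $\tau$, this also holds almost surely.

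**Step 2: Lipschitz dependence.** On any Hilbert space, let $\chi(h)=\phi(|h|^2)h$, where $\phi\in C_c^\infty(\mathbb R)$ equals $1$ on $[0,4]$. Replace each coefficient, say $G$, by
$$\widetilde G(u,h,\delta)=\Big(G(u),\ \int_0^1DG\big(u+r\chi(\delta)\chi(h)\big)\chi(h)\,dr,\ 0\Big).$$
If $G\in\mathcal L^{k+1}$, then $\widetilde G\in\mathcal L^k$.

The resulting *extended equation* is again admissible. For (1.1), its operator is $A\oplus A\oplus0$ on $H\oplus H\oplus\mathbb R$. For (1.2), it is a system with $2m+1$ components, in which we take $\delta$ spatially constant.

In both cases $\delta$ is constant in time. If $|\delta|\le1$, then $u+\delta h$ solves the original equation until $|h|$ first reaches $2$.

Apply the ball property to any countable family of extended trajectories, with reference trajectory $(v,0,0)$, radius $2\rho+2$ and $\varepsilon=1/(4\rho+4)$. For small $\tau$, with probability at least $1-2T\tau$, on every cell $[a,b]$ and for all $s\in\mathbb D\cap[a,b]$,
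$$|u_s|,|v_s|\le\rho,\quad|h_s|,|\delta|\le1\quad\Longrightarrow\quad\sup_{[s,b]}|h|\le\tfrac32.\tag{5.2}$$

Use the family indexed by $u,u'\in\mathcal U_{T,R}$ and the times $s\in\mathbb D$ at which both are defined. Its members start at $s$ from
$$\big(u_s,\ (u'_s-u_s)/\delta,\ \delta\big),\qquad\delta=|u'_s-u_s|,$$
with $0/0=0$. On $\Omega_\rho$, (5.2) shows that a distance of at most $1$ at most doubles within a cell. Therefore
$$|u_{s,t}(x)-u_{s,t}(x')|\le2^n|x-x'|$$
for members of $\mathcal U_{T,R}$ with $|x-x'|\le2^{-n}$. Subdividing segments removes this last restriction.

The probability of this conclusion can be made arbitrarily close to one. Hence, almost surely, for all $T$ and $R$,
$$|u_{s,t}(x)-u_{s,t}(x')|\le C(\omega,T,R)\,|x-x'|\quad\text{on }\mathcal U_{T,R}.\tag{5.3}$$

**Step 3: the semiflow.** For $s\in\mathbb D$, (5.3) extends $u_{s,t}$ to a continuous map $\psi_{s,t}:E\to E$. Approximation by $E_0$-valued data shows that $\psi_{s,\cdot}(\xi)$ is the solution from any $\mathcal F_s$-measurable $\xi$. By uniqueness and continuity, almost surely
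$$\psi_{s,t}=\psi_{r,t}\circ\psi_{s,r}\qquad(s\le r\le t,\ \ s,r\in\mathbb D).$$

Put $\psi_{s,t}=\mathrm{id}$ for $t<s$. For dyadic $s\le r$ in $[-T,T]$, boundedness and (5.3) give
$$\sup_{|t|\le T}|\psi_{s,t}x-\psi_{r,t}x|\le C(\omega,T,|x|)\sup_{s\le t\le r}|\psi_{s,t}x-x|.$$
By (5.1), for each $x$ the right side tends to zero uniformly as $r-s\to0$. So $\psi$ extends to all real $s$ as a semiflow that is jointly continuous in $(s,t,x)$. Boundedness, (5.1) and (5.3) persist.

For a fixed real $s$, take dyadic $s_j\downarrow s$. The solution $u$ from $x$ at time $s$ satisfies $u_t=\psi_{s_j,t}(u_{s_j})\to\psi_{s,t}x$ almost surely. So $\psi_{s,\cdot}x$ is that solution.

For $s<t$, write $\psi_{s,t}=\psi_{t-\tau,t}\circ\psi_{s,t-\tau}$. By (5.1), the image of a bounded set lies within $o(1)$ of $S(\tau)B$ as $\tau\to0$, for a fixed ball $B$. Each $S(\tau)B$ is relatively compact, so the image is totally bounded.

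**Step 4: smoothness.** We show by induction on $k$, for all admissible equations at once, that almost surely every $\psi_{s,t}$ lies in $\mathcal L^k_{\rm loc}$. The case $k=0$ is (5.3).

Let $k\ge1$. The extended equation has coefficients in $\mathcal L^k$, so it has a semiflow of class $\mathcal L^{k-1}_{\rm loc}$. Let $h_{s,t}(x,y,\delta)$ be its second component.

Apply (5.2) to the extended trajectories with data $x,y\in E_0$ and $\delta\in\mathbb Q$, and extend by continuity. Almost surely, for every $T,R$ there is a $\tau$ such that
$$\psi_{s,t}(x+\delta y)-\psi_{s,t}(x)=\delta\,h_{s,t}(x,y,\delta)$$
whenever $|x|\le R$, $|y|,|\delta|\le1$, and $s\le t$ lie in one cell.

Thus $\psi_{s,t}$ has directional derivatives $h_{s,t}(x,y,0)$. Being continuous in $(x,y)$, they define a bounded linear operator $D\psi_{s,t}(x)$. As functions of $x$, they are of class $\mathcal L^{k-1}$ on $\{|x|<R\}$, uniformly in $|y|\le1$. By Taylor's formula, $D\psi_{s,t}$ is then of class $\mathcal L^{k-1}$ there in operator norm. So $\psi_{s,t}$ is of class $\mathcal L^k$ on that ball.

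Composing over finitely many cells, and using boundedness, gives the claim for all $s\le t$.

**Step 5: perfection.** Let $\Omega_0$ be the set of $\omega$ for which there exists a jointly continuous semiflow $\psi$, of class $\mathcal L^k_{\rm loc}$ and compact for $s<t$, such that
$$\psi_{s,s+\cdot}(x)=\Phi_x(\theta_s\omega)\qquad\text{for all }x\in E_0\text{ and Lebesgue-almost all }s.$$
By Steps 3 and 4 and Fubini's theorem, $\Omega_0$ has full measure. By continuity, such a semiflow $\psi(\omega)$ is unique.

If $\omega\in\Omega_0$, then $(\psi_{s+r,t+r}(\omega))_{s\le t}$ meets the definition for $\theta_r\omega$. Hence $\Omega_0$ is shift-invariant and
$$\psi_{s,t}(\theta_r\omega)=\psi_{s+r,t+r}(\omega).$$
So $\varphi(t,\omega,x)=\psi_{0,t}(\omega)x$ satisfies the cocycle identity everywhere on $\Omega_0$.

For $x\in E_0$ we have $\varphi(t,\omega,x)=\lim_jj\int_0^{1/j}\Phi_x(\theta_s\omega)(t)\,ds$, which is measurable in $\omega$. Continuity in $(t,x)$ gives joint measurability. ∎

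## 6. Dissipative drifts: proof of Theorem 2(b)

For integers $R\ge1$, put $f_R(a)=f(R\chi(a/R))$. This map lies in $\mathcal L^{k+1}$, equals $f$ on $\{|a|\le2R\}$, and has Lipschitz constant at most $CR^\nu$. Let $\psi^R$ be the semiflow of (1.2) with drift $f_R$. We claim that, for each $T$,
$$\mathbb P\big(|\psi^R_{s,t}x|<2R\text{ for all }|x|\le R,\ -T\le s\le t\le T\big)\to1\qquad(R\to\infty).\tag{6.1}$$

**The claim implies the theorem.** By local uniqueness and continuity, almost surely $\psi^{R'}_{s,\cdot}x=\psi^R_{s,\cdot}x$ for all $s,x$ and $R'\ge R$, as long as the latter has norm less than $2R$. Almost surely, for each $T$, the event in (6.1) occurs for infinitely many $R$. So $\psi^R$ is eventually independent of $R$ on each bounded set of $(s,t,x)$. The limit is a continuous compact semiflow of class $\mathcal L^k_{\rm loc}$ that solves (1.2). Step 5 of Section 5 applies to it.

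**Bounding the noise.** Let $\epsilon_0>0$ be a small constant. Choose $\tau$ with $\epsilon_0/2<\tau R^\nu\le\epsilon_0$, and put $\Theta=\tau^{-\gamma/2}$. With $\hat g=g(u)+(\ell-1)g(0)$, consider the following system for $(u,y,\ell)$:
$$du=\big(\Delta u+f_R(u)+(\ell-1)f(0)\big)dt+\hat g\,dW,\qquad dy=\Delta y\,dt+\Theta\hat g\,dW,\qquad d\ell=\Delta\ell\,dt.$$
Zero is a trajectory of this system. For the datum $(x,0,1)$ at time $s$, the first component is $u_t=\psi^R_{s,t}x$, and $y=\Theta(u-\bar u)$, where
$$\bar u_t=S(t-s)x+\int_s^tS(t-r)f_R(u_r)\,dr.$$

For this system, $\eta(\tau)\le C(\epsilon_0+\tau^{\gamma/2})$. Fix $\epsilon_0$ so that, for large $R$, Proposition 4 applies with $C_3\eta(\tau)\le1/3$. Apply it on every cell with $v=0$ and $\rho=3R$, and extend by continuity in $(s,x)$. With probability at least $1-2T\tau$,
$$|u_t-\bar u_t|\le R/\Theta\tag{6.2}$$
for all $|x|\le2R$ and all $s\le t$ in one cell.

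**The maximum principle.** Work on this event, with $R$ large. As long as $|u_t|\le2R$, we have $|f_R(u_t)-f(\bar u_t)|\le CR^{1+\nu}/\Theta$. So there is $c'>0$, independent of $R$, such that at spatial points where $|\bar u_t(z)|\ge R/2$,
$$\frac{\bar u_t(z)}{|\bar u_t(z)|}\cdot f_R(u_t(z))\le-c'R^{1+\nu}.$$
Moreover $\bar u_{t+h}=S(h)\big(\bar u_t+hf_R(u_t)\big)+o(h)$ in $E$, and $S(h)$ is a contraction. Hence the upper right Dini derivative of the supremum norm $|\bar u_t|$ is at most $-c'R^{1+\nu}$ whenever $|\bar u_t|>R/2$. With (6.2), this gives
$$|u_t|\le\max\big(R/2,\ |x|-c'R^{1+\nu}(t-s)\big)+R/\Theta.$$

If $|x|\le3R/2$, the right side is less than $2R$, so the estimate holds to the end of the cell. A solution starting with $|x|\le R$ thus ends its first cell with norm at most $3R/2$. Each full cell maps the ball of radius $3R/2$ into itself, because $c'R^{1+\nu}\tau\ge c'\epsilon_0R/2\ge R/\Theta$ for large $R$. This proves (6.1). ∎

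## 7. Necessity of the trace condition

The example is linear, in the spirit of Skorokhod's. Suppose $\operatorname{tr}(1+A)^{-1}=\infty$, and define $A_0=\lfloor A\rfloor+1$ by functional calculus. Then $A-A_0$ is bounded, and $A_0$ has an orthonormal eigenbasis $(e_n)_{n\ge0}$ with eigenvalues $\lambda_n\ge1$. Since $A_0\le1+A$, we have $\sum_n\lambda_n^{-1}=\infty$.

Let $(e'_n)_{n\ge1}$ be an orthonormal basis of $U$, with associated Brownian motions $W^n$. Define
$$F(u)=(A-A_0)u,\qquad G(u)e'_n=\langle u,e_n\rangle e_0\quad(n\ge1).$$
Both maps are bounded and linear, since $\|G(u)\|_{L_2}\le|u|$.

For a finite sum $x=\sum_{n\ge1}x_ne_n$, the solution at time $1$ satisfies
$$\langle u_1(x),e_0\rangle=\sum_nx_n\xi_n,\qquad\xi_n=\int_0^1e^{-\lambda_0(1-t)}e^{-\lambda_nt}\,dW^n_t.$$
The $\xi_n$ are independent centred Gaussian variables with $\operatorname{Var}\xi_n\ge c/\lambda_n$ for some $c>0$. Hence
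$$\mathbb E\exp\Big(-\sum_n\xi_n^2\Big)=\prod_n(1+2\operatorname{Var}\xi_n)^{-1/2}=0,$$
so $\sum_n\xi_n^2=\infty$ almost surely.

It follows that, almost surely, $u_1$ is unbounded on the countable set of finite rational combinations of the $e_n$ in any ball about $0$. No version of $x\mapsto u_1(x)$ is continuous, and so there is no RDS. This completes the proof of Theorem 1. ∎
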